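\documentclass[11pt, leqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{propo}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\p}{\partial}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\N}{\mathcal N}

\title[The second boundary value problem on polytopes]{Sharp global second derivative estimates for the Monge-Amp\`ere equation on convex polytopes with natural boundary condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the optimal global regularity of optimal transport maps between convex polytopes in $\R^n$ with positive H\"older densities. The second derivatives of the potential grow at most like the power $n-1$ of the logarithm of the distance to the boundary, and this rate is attained by the map from a cube to a slightly sheared cube. We also give a necessary and sufficient condition for the map to be Lipschitz, which involves only the faces of codimension one and two.
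\end{abstract}
\maketitle

\section{Introduction and statement of the main results}

This paper determines, in all dimensions, how fast the second derivatives of a solution to the second boundary value problem for the Monge-Amp\`ere equation can grow in a convex polytope, and when they stay bounded.

Let $P,Q\subset\R^n$, $n\ge2$, be bounded convex domains, and suppose that for some $\alpha\in(0,1)$
\begin{equation}\label{dens}
0<f\in C^\alpha(\ov P),\qquad 0<g\in C^\alpha(\ov Q),\qquad \int_Pf=\int_Qg .
\end{equation}
By Brenier's theorem \cite{B}, the optimal map from $f$ to $g$ for the quadratic cost is $T=\nabla u$, where $u$ is the convex solution of
\begin{equation}\label{MA}
\det D^2u=\frac{f}{g(\nabla u)}\quad\text{in }P,\qquad \nabla u(P)=Q .
\end{equation}
Caffarelli \cite{C1,C2,C3} showed that $u$ is $C^{2,\alpha}$ in the interior and $C^{1,\gamma}$ up to the boundary for a small $\gamma>0$. On smooth uniformly convex domains, global $C^{2,\alpha}$ estimates are due to Delano\"e \cite{D}, Urbas \cite{U} and Caffarelli \cite{C4}, and Chen-Liu-Wang \cite{CLW1} extended them to convex $C^{1,1}$ domains. Without any smoothness of the boundary, global $C^{1,1-\eps}$ and $W^{2,p}$ estimates were proved by Savin-Yu \cite{SY} in the plane and by Collins-Tong \cite{CT} in all dimensions. The paper \cite{CT} also reaches $C^{2,\alpha}$ on $C^{1,\alpha}$ convex domains, and it characterizes the points of a planar polygon at which $u$ is pointwise $C^{1,1}$. Maps between cubes are smoother, by reflection \cite{J,CLW2}. Most recently, Collins-Firester-Tong \cite{CFT} related the dichotomy between regular and singular behavior at a boundary point to affine degenerations of the pair of tangent cones, and gave criteria for the existence and non-existence of homogeneous solutions between cones.

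For the Dirichlet problem, Le-Savin \cite{LS} showed that on a polygon the solution is $C^2$ exactly when a $C^2$ subsolution exists, by classifying the global solutions in an angle. Huang-Shen \cite{HS} treated polytopes in higher dimensions. Here we study the corresponding questions for \eqref{MA}. Second derivatives are often unbounded in this problem, so one needs both a growth rate and a criterion for boundedness.

From now on $P$ and $Q$ are open convex polytopes. We denote their closed facets by $F_i$ and $G_j$, and the inner unit normals by $\nu_i$ and $\omega_j$. We write $d(x)=\dist(x,\p P)$, and $\sigma_k(H)$ for the $k$th elementary symmetric function of the eigenvalues of $H$. Our main estimate is the following.

\begin{thm}\label{T1}
Let $P,Q\subset \R^n$ be bounded convex polytopes, and let $u$ solve \eqref{dens}-\eqref{MA}. Then
\begin{equation}\label{main}
\sigma_k(D^2u(x))\le C\,(1+|\log d(x)|)^{k(n-k)}\qquad\text{for }x\in P,\quad 1\le k\le n-1 .
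\end{equation}
In particular $|D^2u|\le C(1+|\log d|)^{n-1}$. Moreover,
\begin{equation}\label{loglip}
|T(x)-T(\bar x)|\le C\,|x-\bar x|\,\big(1+\big|\log|x-\bar x|\big|\big)^{n-1}\qquad\text{for }x,\bar x\in\ov P .
\end{equation}
The constant $C$ depends only on $P$, $Q$, $\alpha$, and the $C^\alpha$ norms and lower bounds of $f$ and $g$.
\end{thm}

\begin{rem}
The polytopes need not be simple or related to each other in any way. Estimate \eqref{main} implies that $\exp(c|D^2u|^{1/(n-1)})$ is integrable in $P$ for some $c>0$. To our knowledge, the best estimates available for $n\ge3$ were the $C^{1,1-\eps}$ and $W^{2,p}$ bounds of \cite{CT}.
\end{rem}

All the exponents in Theorem \ref{T1} are optimal, even for uniform densities and for polytopes close to a cube.

\begin{thm}\label{T2}
Let $f=g=1$, $P=(0,1)^n$ and
$$Q=\{0<y_1<1,\quad 0<y_{k+1}-\eps k(n-k)y_k<1\ \text{ for }1\le k\le n-1\},$$
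with $\eps>0$ small. There are $c>0$, points $x^j\to0$ in $P$ and numbers $r_j\to0^+$ such that
$$\sigma_k(D^2u(x^j))\ge c\,|\log d(x^j)|^{k(n-k)}\ \text{ for all }k,\qquad |T(r_je_n)-T(0)|\ge c\,r_j|\log r_j|^{n-1}.$$
\end{thm}

Our last result decides when the logarithms are absent.

\begin{thm}\label{T3}
In the setting of Theorem \ref{T1}, $u\in C^{1,1}(\ov P)$ if and only if the following two conditions hold.

(a) $T$ maps each facet of $P$ onto a facet of $Q$. We then label the facets so that $T(F_i)=G_i$.

(b) Whenever $F_i\cap F_j$ has dimension $n-2$, the numbers $\nu_i\cdot\omega_j$ and $\nu_j\cdot\omega_i$ are both zero or both nonzero.
\end{thm}

No condition is needed on faces of codimension three or more. By (a), an optimal map between polytopes of different combinatorial types is never Lipschitz. Like the existence of a subsolution in \cite{LS}, condition (a) depends in general on the data and not only on the domains. It is automatic if the facets can be paired so that $\nu_i\cdot\omega_j\le0$ for $i\ne j$; see Lemma \ref{contact}. For example, every optimal map from a product of regular simplices onto itself, with densities as in \eqref{dens}, is Lipschitz. The main content of Theorem \ref{T3} is the sufficiency. The necessity comes from the non-existence of homogeneous solutions between certain wedges, in the spirit of \cite{CT,CFT}.

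The proofs avoid any classification of solutions in cones. The section of height $e^{-t}$ at a point is comparable to an ellipsoid with semi-axes $e^{-t/2}\lambda_1\le\dots\le e^{-t/2}\lambda_n$, where $\lambda_1\cdots\lambda_n=1$. The monotonicity formula of \cite{CT} shows that the $\lambda_i$ vary slowly, but it does not bound their drift by any power of $t$. We prove that, up to bounded and integrable errors, the functions $s_k=-\log(\lambda_1\cdots\lambda_k)$ satisfy the system
\begin{equation}\label{toda}
s_k'\le C\,e^{s_{k+1}+s_{k-1}-2s_k},\qquad s_0=s_n=0 .
\end{equation}
This gives $s_k\le\frac12k(n-k)\log t+C$. The right hand side of \eqref{toda} is a multiple of $\lambda_k/\lambda_{k+1}$. When this ratio is small, the span $V$ of the $k$ short axes is almost invariant under the reflections defined by matching facets, and $\log\det(D^2u|_V)$ is almost a subsolution of the linearized Neumann problem. To obtain the sharp exponents, the error must be linear in $\lambda_k/\lambda_{k+1}$. We achieve this by comparing $u$ with a model solution whose densities vanish on the boundary, and by working with integrals that are Lipschitz with respect to the uniform norm of the potential.

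Several ingredients have earlier sources. The function $x\cdot\nabla u$ is the squared distance in the geometry of Kim-McCann-Warren \cite{KMW}, and it was used in \cite{Y,CT}. When $V$ is a line, the subsolution property is Pogorelov's computation, and comparison with a model that is flat along a line goes back to \cite{C4}. For general $V$ it is a real form of the Bochner formula for holomorphic multivector fields. The exponents $k(n-k)$ are familiar from the norm estimates for a maximal Jordan block in Hodge theory \cite{Sch}, although we use only the analogy.

The paper proceeds as follows. Section \ref{S2} describes the shape of sections. Section \ref{S3} contains the key estimate for $\det(D^2u|_V)$. Theorems \ref{T1}, \ref{T3} and \ref{T2} are proved in Sections \ref{S4}, \ref{S5} and \ref{S6}, respectively.

\section{Monotonicity and the shape of sections}\label{S2}

In this section we set up the rescalings used throughout. Constants $c,C,\gamma>0$ depend only on the data listed in Theorem \ref{T1}, and $X\approx Y$ means $cX\le Y\le CX$. We write $P=\{\ell_i>0\}$ and $Q=\{m_j>0\}$, where $\ell_i$, $m_j$ are affine with gradients $\nu_i$, $\omega_j$.

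\subsection{Known results}
A density on a convex domain $X$ is \emph{doubling} if, for ellipsoids $\mathcal E$ centered in $\ov X$, the mass of $\mathcal E\cap X$ is at most a fixed multiple of the mass of $\frac12\mathcal E\cap X$. We use the following results of Caffarelli \cite{C1,C2,C3} and Jhaveri-Savin \cite[Theorem 1.1 and Section 3]{JS}; see also \cite[Section 2]{CT}.

\begin{thm}\label{known}
Let $u$ be the Brenier potential between positive doubling densities on bounded convex domains $X$, $Y$. Then $u^*(y)=\sup_{x\in X}(x\cdot y-u(x))$ belongs to $C^{1,\gamma}_{loc}(\R^n)$, and the same holds with the roles of $X$ and $Y$ exchanged. Hence $\nabla u:\ov X\to\ov Y$ is a homeomorphism that maps $X$ onto $Y$, and for $y=\nabla u(x)$, $\bar y=\nabla u(\bar x)$,
\begin{equation}\label{strict}
|x-\bar x|+|y-\bar y|\le C\big((x-\bar x)\cdot(y-\bar y)\big)^{\gamma'} .
\end{equation}
Here $\gamma,\gamma',C$ depend on $n$, the doubling constants, and the inner and outer radii of $X$, $Y$. If the densities are locally H\"older, then $u\in C^2(X)$. If they are smooth near $x\in X$ and $\nabla u(x)$, then $u$ is smooth near $x$.
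\end{thm}

We also use the interior estimates of Pogorelov and Caffarelli (see \cite{F}). They state that if $\det D^2u$ is H\"older continuous and bounded below in a compactly contained section comparable to a ball, then $u$ is $C^{2,\alpha'}$ and uniformly convex in the section of half the height, with uniform bounds.

\begin{lemma}\label{contact}
If $x\in F_i$, then $T(x)\in G_j$ for some $j$ with $\nu_i\cdot\omega_j>0$. The same holds for $T^{-1}$.
\end{lemma}

\begin{proof}
Otherwise $\bar y=T(x)-s\nu_i\in\ov Q$ for small $s>0$. Then $\bar x=T^{-1}(\bar y)$ satisfies $(\bar x-x)\cdot(\bar y-T(x))=-s\ell_i(\bar x)\le0$, which contradicts \eqref{strict}.
\end{proof}

The proof only requires the domains to be polyhedral near $x$ and $T(x)$.

\subsection{The monotonicity formula}
Fix $x_0\in\ov P$. After translations we have $x_0=0$, $T(0)=0$ and $u(0)=0$. After multiplying $u$ and the densities by constants $\approx1$, we also have $f(0)=g(0)=1$. On the graph $\Gamma$ of $T$ over $\ov P$ we write
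$$y=T(x),\qquad H=D^2u(x),\qquad \rho=x\cdot y=u(x)+u^*(y).$$
Both $u$ and $u^*$ are nonnegative, and by \eqref{strict}
\begin{equation}\label{fg}
|f(x)-1|+|g(y)-1|\le C\rho^\gamma .
\end{equation}
Fix a smooth nonincreasing function $\psi$ on $\R$ with $\psi=1$ on $(-\infty,1]$ and $\psi=0$ on $[2,\infty)$. Let $\Xi(s)=2n\psi(s)+4s\psi'(s)$. For $t\ge0$, $h=e^{-t}$, and an integrable function $w$ on $P$, put
\begin{equation}\label{avg}
\langle w\rangle_t=h^{-n/2}\int_Pw\,\psi(\rho/h)\,dx,\qquad\text{so that}\quad \frac d{dt}\langle w\rangle_t=\frac{h^{-n/2}}4\int_Pw\,\Xi(\rho/h)\,dx .
\end{equation}
Let $\chi(t)=\langle1\rangle_t$ and $e=H^{-1}(Hx-y)\cdot(Hx-y)$. The next lemma is a version of the monotonicity formula of Collins-Tong \cite{CT} and its consequences. We include the proof because we need the smooth weight and the error terms.

\begin{lemma}\label{mono}
There are a function $D(t)\ge e^{-\gamma t}$ with $\int_0^\infty D\le C$, and symmetric positive matrices $A(t)=A(x_0,t)$ with determinant $1$, such that:

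(i) $\chi'\le D$ and $h^{-n/2-1}\int_P|\psi'(\rho/h)|\,e\,dx\le4D$;

(ii) $|\{\rho<h\}|\ge ch^{n/2}$, $\ P\cap\{u<2h\}\subset C\sqrt h\,AB_1$, and $Q\cap\{u^*<2h\}\subset C\sqrt h\,A^{-1}B_1$;

(iii) $|A(s)^{-1}A(t)|\le C_\theta e^{\theta|t-s|}$ for every $\theta>0$ and $s,t\ge0$.
\end{lemma}

\begin{proof}
In each computation we rescale so that $h=1$.

{\it Step 1: Monotonicity.} The maps $T$ and $T^{-1}$ are continuous and in $W^{1,1}$, being gradients of Lipschitz convex functions that are $C^2$ in the interior. The divergence theorem for $\psi(\rho)x$ and $\psi(\rho)y$ gives
$$\int_P\big[n\psi+\psi'(\rho+Hx\cdot x)\big]dx=\mathcal B,\qquad \int_Q\big[n\psi+\psi'(\rho+H^{-1}y\cdot y)\big]dy=\mathcal B^*.$$
The boundary integrals $\mathcal B,\mathcal B^*$ are nonnegative by convexity. In particular
$$\int|\psi'|(Hx\cdot x+H^{-1}y\cdot y)\,dx\le C\chi.$$
By \eqref{fg}, $dy=(1+O(e^{-\gamma t}))dx$ on the support of $\psi$. Since $e=Hx\cdot x+H^{-1}y\cdot y-2\rho$, adding the two identities yields
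\begin{equation}\label{chi}
4\chi'=\mathcal B+\mathcal B^*+\int|\psi'|\,e\,dx+O(e^{-\gamma t}\chi).
\end{equation}
Hence $\chi(t)\ge c\chi(0)\ge c$, which gives the first assertion of (ii).

Let $S=P\cap\{u<2\}$ and $S^*=Q\cap\{u^*<2\}$, and let $\mathcal E\subset S$ be the John ellipsoid. The volume of $T(\frac12\mathcal E)$ is at most $C/|\mathcal E|$ by convexity, and at least $c|\mathcal E|$ by the equation. So $|S|\le C$, and likewise $|S^*|\le C$. It follows that $\chi+|\chi'|\le C$. We define $D=\chi'+C_0e^{-\gamma t}$ with $C_0$ large. Then (i) holds, $\int D\le C$, and $\mathcal B\le4D\le C$.

{\it Step 2: Shape.} Since $|S|\approx1$, we can choose unimodular coordinates in which $S\subset B_C$. A part of $\{\rho<1\}$ of measure $c$ lies at distance at least $c$ from $\p S$, and there $|T|\le C$. Thus $|S^*\cap B_C|\ge c$. As $S^*$ is convex and $|S^*|\le C$, it lies in a ball $B_C$ as well. In these coordinates the matrix
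$$\Sigma(t)=h^{-1}\langle x\otimes x\rangle_t$$
is comparable to the identity. Therefore (ii) holds if, in the original coordinates, $A$ is the multiple of $\Sigma^{1/2}$ with determinant $1$.

{\it Step 3: Slow variation.} In the coordinates of Step 2, apply the divergence theorem to $\psi(\rho)(x\cdot\xi)^2x$ with $|\xi|=1$. We get
$$2\Sigma'\xi\cdot\xi=\int(x\cdot\xi)^2\big[(n+2)\psi+2\rho\psi'\big]dx=O(\mathcal B)-\int(x\cdot\xi)^2\psi'\,(Hx\cdot x-\rho)\,dx .$$
Since $|Hx\cdot x-\rho|^2\le e\,Hx\cdot x$, the right side is $O(\sqrt D)$. Hence $\pm\Sigma'\le(\theta+C_\theta D)\Sigma$. This inequality does not depend on the coordinates, and (iii) follows by integration.
\end{proof}

\subsection{Rescalings}
The \emph{rescaling at $(x_0,t)$} is obtained by substituting
$$x=\sqrt h\,A\hat x,\qquad y=\sqrt h\,A^{-1}\hat y,\qquad u=h\hat u .$$
In the following list we drop the hats.

\smallskip
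(R1) By Lemma \ref{mono}(ii) at all heights, and (iii) with $\theta=1/4$,
$$|x|\le C(u^{1/4}+u^{3/4})\ \text{ in }\ov P,\qquad |y|\le C\big((u^*)^{1/4}+(u^*)^{3/4}\big)\ \text{ in }\ov Q .$$
On $\Gamma$ we have $u,u^*\le\rho\le|x||y|$. So $|y|\le C(1+|x|^3)$ and $|x|\le C(1+|y|^3)$, and $\rho\ge c$ when $|y|\ge1/2$. By \eqref{fg}, $|f-1|$ and $|g-1|$ are at most $C_re^{-\gamma t}$ in $B_r$.

\smallskip
(R2) The set $P\cap B_C$ contains a ball $B_c(a)$. If $x_1\in\ov P\cap B_r$, this ball lies in the section of height $C_r$ at $x_1$. By (R1) at $x_1$, the unimodular matrix $A(x_1,t)^{-1}A(x_0,t)$ and its inverse are bounded by $C_r$. So (R1) also holds with center $x_1$ and constants $C_r$. In particular $u$ is uniformly strictly convex, and $T$, $T^{-1}$ are uniformly $C^{1/3}$, on bounded sets. Hence $b=T(a)$ satisfies $B_c(b)\subset Q\cap B_C$, after decreasing $c$.

\smallskip
(R3) Every minor of $H$ is bounded by $\det(I+H)$, and the map $x+T(x)$ is injective. So all minors of $H$ are bounded in $L^1(P\cap B_r)$ by $C_r$. In particular $H\approx I$ on a subset of $\{\rho<1\}$ of measure $c$.

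\smallskip
In terms of the original variables, the rescaled facets have unit normals
$$\hat\nu_i=A\nu_i/p_i,\qquad \hat\omega_j=A^{-1}\omega_j/p_j^*,\qquad\text{where}\quad p_i=|A\nu_i|,\quad p_j^*=|A^{-1}\omega_j| .$$
Their hyperplanes lie at distances $e^{t/2}\ell_i(x_0)/p_i$ and $e^{t/2}m_j(T(x_0))/p^*_j$ from the origin. We fix a small $\tau$ now, and a large $R$ in Section \ref{S3}. We call $t$ \emph{regular} if none of these distances belongs to $(\tau,R)$. The facets at distance at most $\tau$ are then called \emph{active}, and we denote their index sets by $I$ and $J$. By Lemma \ref{mono}(iii), the set of times that are not regular has measure at most $C$. By (R2), for small $\tau$,
\begin{equation}\label{inward}
\hat\nu_i\cdot a\ge c\quad(i\in I),\qquad \hat\omega_j\cdot b\ge c\quad(j\in J).
\end{equation}

\begin{lemma}\label{partner}
There is $c_0>0$ such that, at a regular time, for each $i\in I$ there is $j\in J$ with $\hat\nu_i\cdot\hat\omega_j\ge c_0$. The same holds with $I$ and $J$ exchanged.
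\end{lemma}

\begin{proof}
Otherwise, by \eqref{inward}, the point $y=-\hat\nu_i+Cc_0b$ belongs to the rescaled $\ov Q$, and $1/2\le|y|\le2$. Its preimage $x$ satisfies $|x|\le C$ and $\hat\nu_i\cdot x\ge-\tau$. So $\rho\le\tau+Cc_0$, which contradicts (R1) if $\tau$ and $c_0$ are small.
\end{proof}

\section{Growth of partial determinants}\label{S3}

In this section we work in the rescaling at a regular time $t$. We drop the hats, and $\ell_i$, $m_j$ are normalized to have unit gradients. Given a subspace $V$, we write $x=(x',x'')\in V\times V^\perp$, and similarly for other vectors. We denote by $H|_V$ the restriction of the quadratic form $H$ to $V$.

We say that $V$ is \emph{$\eps$-adapted} if there are partitions $I=I_1\sqcup I_2$ and $J=J_1\sqcup J_2$ such that
\begin{equation}\label{adapted}
|\nu_i'|\le\eps\ \ (i\in I_2),\qquad|\omega_j''|\le\eps\ \ (j\in J_1),\qquad\nu_i\cdot\omega_j=0\ \ (i\in I_1,\ j\in J_2).
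\end{equation}

\begin{propo}\label{key}
If $V$ is $\eps$-adapted for some $\eps\ge0$, then
$$\int_P\Xi(\rho)\det(H|_V)\,dx\le C\,\big(\eps+D(t)\big).$$
\end{propo}

Since $D\ge e^{-\gamma t}$, we may increase $\eps$ and assume that $\eps>0$ and that $|f-1|,|g-1|\le\eps$ in $B_R$. By (R3), we may also assume that $\eps$ is small.

\subsection{The model problem}
Put $\tilde\nu_i=\nu_i$ for $i\in I_1$ and $\tilde\nu_i=(0,\nu_i'')$ for $i\in I_2$. Put $\tilde\omega_j=(\omega_j',0)$ for $j\in J_1$ and $\tilde\omega_j=\omega_j$ for $j\in J_2$. Then
\begin{equation}\label{orth}
\tilde\nu_i\cdot\tilde\omega_j=0\qquad\text{for }(i,j)\in(I_1\times J_2)\cup(I_2\times J_1).
\end{equation}
Define $\tilde\ell_i=\ell_i(0)+\tilde\nu_i\cdot x+(R+1)\eps$ and $\tilde m_j=m_j(0)+\tilde\omega_j\cdot y+(R+1)\eps$. In $B_R$,
\begin{equation}\label{close}
\eps\le\tilde\ell_i-\ell_i\le(2R+1)\eps,\qquad \eps\le\tilde m_j-m_j\le(2R+1)\eps .
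\end{equation}
Let $R_0$ be a large constant, to be fixed below. By (R1) we can choose $R_1\ge R_0+3$ with $T(\ov P\cap B_{R_0+3})\subset B_{R_1}$, and we set $R=R_1+1$. The model domains are
$$\tilde P=\{\tilde\ell_i>0,\ i\in I\}\cap B_{R_0+2},\qquad\tilde Q=\{\tilde m_j>0,\ j\in J\}\cap B_{R_1}.$$
Fix a smooth concave function $\vartheta$ on $[0,\infty)$ with $\vartheta(0)=0$ and $\vartheta=1$ on $[1,\infty)$. The model densities are
$$\tilde f=\prod_{i\in I}\vartheta(\tilde\ell_i/\eps)^2=e^{-W},\qquad \tilde g=\prod_{j\in J}\vartheta(\tilde m_j/\eps)^2=e^{-W^*}.$$
They are doubling because $\vartheta$ is concave. They are at most $1$, and they equal $1$ on $\ov P\cap\tilde P$ and $\ov Q\cap\tilde Q$, respectively.

\begin{lemma}\label{model}
There is a convex function $v$ such that $\nabla v:\ov{\tilde P}\to\ov{\tilde Q}$ has the properties listed in Theorem \ref{known}, and
$$\tilde g(\nabla v)\det D^2v=\tilde f\quad\text{in }\tilde P\cap B_{R_0},\qquad|v-u|\le C\eps\quad\text{in }P\cap B_{R_0+1}.$$
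\end{lemma}

\begin{proof}
For a large constant $K$, consider the barriers
$$u_-(x)=\frac{u((1+4\eps)x+K\eps a)}{1+4\eps},\qquad u_+(x)=(1-4\eps)u(x)-K\eps\,b\cdot x .$$
By \eqref{inward} and \eqref{close}, $u_-$ is defined and $C^2$ near $\ov{\tilde P}$, and $\nabla u_+(P)\supset\tilde Q$. In $\ov{\tilde P}$ we have $\det D^2u_->1$ and $\nabla u_-\in Q\cap B_{R_1}$. In $P\cap B_{R_0+2}$ we have $\det D^2u_+<1$ and $|u_\pm-u|\le C\eps$.

{\it Step 1: Existence.} Let $\kappa(x)=\kappa_0(|x|-R_0)_+$ with $\kappa_0>0$. We solve
\begin{equation}\label{pen}
\tilde g(\nabla v)\det D^2v=e^{\kappa(v-u_-)}\tilde f\quad\text{in }\tilde P,\qquad\nabla v(\tilde P)=\tilde Q .
\end{equation}
The properties of $u_-$ give $\int\tilde f<\int\tilde g$, and by \eqref{inward} the set $\tilde P$ reaches $\p B_{R_0+2}$. So for each convex $R_1$-Lipschitz function $w$ on $\tilde P$ with $w(0)=0$, there is a unique constant $c(w)$ for which $e^{\kappa(w+c(w)-u_-)}\tilde f$ has the same mass as $\tilde g$. Send $w$ to the Brenier potential between these two densities, normalized to vanish at $0$. By the stability of Brenier potentials, this is a continuous map of a compact convex subset of $C(\ov{\tilde P})$ into itself. Schauder's theorem gives a fixed point $w$, and $v=w+c(w)$ solves \eqref{pen}. Both densities are doubling and locally Lipschitz, so Theorem \ref{known} applies. We use it only qualitatively.

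{\it Step 2: $v>u_-$.} Let $v-u_-$ attain its minimum over $\ov{\tilde P}$ at $x_1$. Then $\nabla u_-(x_1)\in\tilde Q$ is a subgradient of $v$ at $x_1$ relative to $\ov{\tilde P}$. It is also the gradient of $v$ at an interior point, and by strict convexity that point is $x_1$. At $x_1$ we have $\tilde g(\nabla v)=1$ and $D^2v\ge D^2u_-$. So $e^{\kappa(v-u_-)}>1$ there, which gives $v(x_1)>u_-(x_1)$.

{\it Step 3: The upper bound.} The right side of \eqref{pen} has mass $\int\tilde g$, and $v-u_-$ is Lipschitz independently of $\kappa_0$. So we can choose $\kappa_0$ so large that $v\le u_-+\eps$ on $\tilde P\cap\p B_{R_0+1}$. Suppose that the maximum of $v-u_+$ over $\ov P\cap\ov B_{R_0+1}$ is attained at a point $x_1\in B_{R_0+1}$. Then $\nabla v(x_1)\in\nabla u_+(P)$ is a subgradient of $u_+$ at $x_1$, so $x_1\in P$ as in Step 2. At this point $\tilde f=1$ and $D^2v\le D^2u_+$. Hence $e^{\kappa(v-u_-)}<1$, contrary to Step 2. The maximum is therefore attained on $\p B_{R_0+1}$, where $v-u_+\le C\eps$.
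\end{proof}

We extend $u$ from $P\cap B_{R_0}$ to $\R^n$ as the supremum of its tangent planes there, and call the extension $\bar u$. Adding $C\eps a$ moves any point of $\tilde P\cap B_{R_0-1}$ into $P$. Hence
\begin{equation}\label{uv}
|v-\bar u|\le C\eps\qquad\text{in }\tilde P\cap B_{R_0-1}.
\end{equation}

Let $\tilde\Gamma$ be the graph of $\nabla v$ over $\ov{\tilde P}$, and write $\tilde\rho=x\cdot y=v(x)+v^*(y)$ on it. For each $M$ there is a constant $C_M$, independent of $R_0$, with the following property. If $R_0$ is large in terms of $M$, and $\eps$ is small in terms of $R_0$, then on both $\Gamma$ and $\tilde\Gamma$
\begin{equation}\label{loc}
x\cdot y\le M(1+|x|+|y|)\quad\Longrightarrow\quad|x|+|y|\le C_M<R_0/2 .
\end{equation}
On $\Gamma$ this follows from (R1). For $\tilde\Gamma$, fix a large $r$. By (R1) and \eqref{uv}, for large $R_0$ and small $\eps$ we have $v\ge cr^{4/3}$ on $\tilde P\cap\p B_r$ and $v^*\ge cr^{4/3}$ on $\tilde Q\cap\p B_r$. Also $v,v^*\ge-1$ and $v(0),v^*(0)\le1$. By convexity, $\tilde\rho\ge cr^{1/3}(|x|+|y|)$ whenever $|x|+|y|\ge2r$, and \eqref{loc} follows.

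We use \eqref{loc} for finitely many values of $M$, none of which depends on $R_0$. This fixes $R_0$, and hence $R$. We call $\tilde\Gamma\cap\{|x|+|y|<R_0/2\}$ the \emph{inner region}. There the penalization and the truncating spheres play no role.

\subsection{The estimate for the model}
Write $W=W_1+W_2$ and $W^*=W_1^*+W_2^*$ according to the partitions of $I$ and $J$. Then $W_2$ depends only on $x''$, and $W_1^*$ depends only on $y'$. At interior points of the inner region we define
$$d\mu=\tilde f\,dx=\tilde g\,dy,\qquad \beta=\log\det(D^2v|_V)+W_1(x)-W_1^*(y).$$

\begin{lemma}\label{modelest}
We have $\displaystyle\int\Xi(\tilde\rho)\,e^\beta\,d\mu\le C\int\Xi(\tilde\rho)\,d\mu$.
\end{lemma}

\begin{proof}
All computations take place in the inner region, where $\log\det D^2v=-W(x)+W^*(y)$. Let $(v^{ij})=(D^2v)^{-1}$ and
$$L\phi=e^W\p_i(e^{-W}v^{ij}\phi_j)=v^{ij}\phi_{ij}-\nabla W^*(y)\cdot\nabla\phi,\qquad\|\nabla\phi\|^2=v^{ij}\phi_i\phi_j .$$
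The operator $L$ is symmetric with respect to $\mu$, and $Lx=-\nabla W^*$, $Ly=-\nabla W$. Suppose $W(x_1)=W^*(y_1)=0$, and let $\rho_1=(x-x_1)\cdot(y-y_1)$. Since $W$ and $W^*$ are convex and nonnegative,
\begin{equation}\label{Lrho}
L\rho_1=2n-\nabla W\cdot(x-x_1)-\nabla W^*\cdot(y-y_1)\le2n,\qquad\|\nabla\rho_1\|^2\ge4\rho_1 .
\end{equation}
In particular this applies to $\tilde\rho$.

{\it Step 1: $L\beta\ge\gamma_0\|\nabla\beta\|^2$ for some universal $\gamma_0>0$.} At a given point, a linear change of $x$ that preserves $V$, with the dual change of $y$, makes $D^2v=I$. It changes $\beta$ and the equation only by additive constants. Let $p,q$ index coordinates in $V$, let $r$ index the remaining ones, and let $i$ range over all coordinates. Differentiating the equation twice gives
$$L\log\det(v_{pq})=\sum_{p,r,i}v_{pri}^2+\sum_p\big(W^*_{pp}-W_{pp}\big).$$
Also $LW_1=\Delta W_1-\nabla W^*\cdot\nabla W_1$ and $L[W_1^*(y)]=\Delta W_1^*-\nabla W\cdot\nabla W_1^*$. By \eqref{orth}, both scalar products equal $\nabla W_1\cdot\nabla W_1^*$. Therefore
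$$L\beta=\sum_{p,r,i}v_{pri}^2+\sum_r(W_1)_{rr}+\sum_p(W_2^*)_{pp}.$$
Using the equation differentiated once, we find
$$\beta_r=\sum_pv_{ppr}+(W_1)_r,\qquad\beta_p=-\sum_rv_{rrp}+(W_2^*)_p .$$
The concavity of $\vartheta$ gives $D^2W_1\ge c\,\nabla W_1\otimes\nabla W_1$, and likewise for $W_2^*$. The claim follows.

{\it Step 2: The boundary has zero capacity.} Let $\zeta$ be a smooth nondecreasing function with $\zeta=0$ on $[0,1]$ and $\zeta=1$ on $[2,\infty)$. Set
$$\zeta_s=\zeta\Big(\frac{\min_i\tilde\ell_i(x)+\min_j\tilde m_j(y)}s\Big).$$
If there are no active facets, take $\zeta_s=1$; by Lemma \ref{partner}, $I$ and $J$ are empty together. The map $\nabla v$ sends boundary to boundary, so $\zeta_s$ vanishes near the boundary points of the inner region. At interior points $\zeta_s\nearrow1$ as $s\to0$.

Where $\nabla\zeta_s\ne0$ we have $\tilde f,\tilde g\le C_\eps s^2$. Moreover $\|\nabla\tilde m_j(y)\|^2=\p_{\tilde\omega_j}[\tilde m_j(\nabla v)]$. Integrating along lines parallel to $\tilde\omega_j$, on which $\tilde m_j(\nabla v)$ is monotone, we get
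$$\int_{\{0<\tilde m_j(y)<2s\}}\|\nabla\tilde m_j(y)\|^2dx\le Cs .$$
The same bound holds for $\tilde\ell_i$, in the variable $y$. Hence, over the inner region,
\begin{equation}\label{cap}
\int\|\nabla\zeta_s\|^2d\mu\le C_\eps s\to0 .
\end{equation}
We also note that $\int\|\nabla\tilde\rho\|^2d\mu\le C\int\Delta v\,dx+C\int\Delta v^*dy<\infty$.

{\it Step 3: $e^\beta\le C$ on $\{\tilde\rho\le3\}$.} By (R2) and Lemma \ref{model}, for small $\eps$ the gradient $\nabla v$ is close to $b$ in a fixed small ball around $a$. In that ball $W=W^*=0$ and $\det D^2v=1$. A section of $v$ at $a$ of some universal height $2c_1$ is compactly contained in the ball. By Pogorelov's estimate, $\beta\le C$ in the closed section of height $c_1$. This section contains $\{\rho_a\le c_1\}$, where $\rho_a=(x-a)\cdot(y-\nabla v(a))$.

By \eqref{loc} there is $\Lambda$ such that $\rho_a\le\Lambda-1$ on $\{\tilde\rho\le3\}$, and $\{\rho_a\le\Lambda\}$ lies in the inner region. By \eqref{Lrho}, the function $\Phi=e^{-N\rho_a}-e^{-N\Lambda}$ satisfies $L\Phi\ge0$ on $\{c_1\le\rho_a\le\Lambda\}$ if $N$ is large. By Step 1, $Le^{-\gamma_0\beta}\le0$. For a small universal $c_2$, the bounded function
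$$\phi=(c_2\Phi-e^{-\gamma_0\beta})_+$$
vanishes on $\{\rho_a\le c_1\}$ and on $\{\rho_a\ge\Lambda\}$, and it is a subsolution. Testing with $\zeta_s^2\phi$ gives
$$\int\zeta_s^2\|\nabla\phi\|^2d\mu\le4\int\phi^2\|\nabla\zeta_s\|^2d\mu\to0.$$
So $\phi\equiv0$, and the claim follows.

{\it Step 4: Conclusion.} Let $\phi=\int_{\tilde\rho}^\infty\psi\ge0$. By \eqref{Lrho},
$$L\phi=-\Xi(\tilde\rho)+\mathcal D,\qquad\mathcal D=\psi\,(2n-L\tilde\rho)+|\psi'|\,\big(\|\nabla\tilde\rho\|^2-4\tilde\rho\big)\ge0 .$$
By Step 2, $\int\zeta_sL\phi\,d\mu\to0$. Hence $\int\mathcal D\,d\mu=\int\Xi(\tilde\rho)\,d\mu$.

The function $w=e^\beta$ is bounded on $\{\tilde\rho\le3\}$ and satisfies $Lw\ge c\|\nabla w\|^2$ there. Testing with $\zeta_s^2\psi(\tilde\rho-1)^2$ shows that $\|\nabla w\|$ is square integrable on $\{\tilde\rho\le2\}$. By Green's formula and \eqref{cap}, $\int\zeta_s(wL\phi-\phi Lw)\,d\mu\to0$. Since $\phi Lw\ge0$, we obtain
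$$\int\Xi(\tilde\rho)\,w\,d\mu\le\int\mathcal D\,w\,d\mu\le C\int\mathcal D\,d\mu=C\int\Xi(\tilde\rho)\,d\mu .\qedhere$$
\end{proof}

\subsection{Proof of Proposition \ref{key}}
We have $\int_P\Xi(\rho)\,dx=4\chi'\le4D$. So by Lemma \ref{modelest} it suffices to prove
\begin{equation}\label{transfer}
\Big|\int_P\Xi(\rho)\det(H|_V)\,dx-\int\Xi(\tilde\rho)e^\beta d\mu\Big|\le C\eps,\qquad\Big|\int_P\Xi(\rho)\,dx-\int\Xi(\tilde\rho)\,d\mu\Big|\le C\eps .
\end{equation}

{\it Step 1: Partial Legendre coordinates.} Consider the map $z=(y',x'')$ on $\Gamma$ and on $\tilde\Gamma$. It is injective by \eqref{strict}, and it is a local diffeomorphism at interior points. In these coordinates
$$\det(H|_V)\,dx=dz\ \text{ on }\Gamma,\qquad e^\beta d\mu=e^{-W_1^*(y')-W_2(x'')}dz\ \text{ on }\tilde\Gamma .$$
Choose $M$ so that, on both graphs, $|z|<M$ at the point over $a$ and wherever $x\cdot y\le2$. Define the convex set
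$$Z=\{\tilde m_j(y')>(2R+2)\eps\ \ (j\in J_1),\quad\tilde\ell_i(x'')>(2R+2)\eps\ \ (i\in I_2)\}\cap B_M .$$
If $|z|\le M$, then $x\cdot y\le M(|x|+|y|)$, so \eqref{loc} applies.

No boundary point of $\Gamma$ is mapped into $\ov Z$. Indeed, such a point would lie on an active facet $F_i$. If $i\in I_2$, this contradicts \eqref{close}. If $i\in I_1$, then Lemma \ref{contact} and \eqref{adapted} give $m_j(y)=0$ for some $j\in J_1$, which again contradicts \eqref{close}. The same argument applies to $\tilde\Gamma$, by \eqref{orth}. Both graphs are compact and both images meet $Z$. Therefore $\ov Z$ is covered by the interior of each graph.

The points with $x\cdot y\le2$ and $z\notin Z$ have $z$ in finitely many slabs of width $C\eps$ in $B_M$. They contribute $O(\eps)$ to the integrals. On $Z$ the weight $e^{-W_1^*-W_2}$ equals $1$. It remains to compare $\int_Z\Xi(\rho)\,dz$ with $\int_Z\Xi(\tilde\rho)\,dz$.

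{\it Step 2: Integration by parts.} On $\ov Z$ define $U=x'\cdot y'-u(x)$ using $\Gamma$, and $\tilde U=x'\cdot y'-v(x)$ using $\tilde\Gamma$. These are the maxima over $x'$ of $x'\cdot y'-\bar u(x',x'')$ and $x'\cdot y'-v(x',x'')$. Both maxima are attained in $\tilde P\cap B_{R_0/2}$. So \eqref{uv} gives
$$|U-\tilde U|\le C\eps .$$
We have $\nabla U=(x',-y'')$, hence $\rho=X\cdot\nabla U$ with $X=(y',-x'')$. Each entry of $D^2U\,dz$ is, up to sign, a minor of $H$ times $dx$. So $\int_Z|D^2U|\,dz\le C$ by (R3). The same statements hold for $\tilde U$. Now
$$\int_Z\big[\Xi(\rho)-\Xi(\tilde\rho)\big]dz=\int_Z\Theta\,X\cdot\nabla(U-\tilde U)\,dz,\qquad\Theta=\int_0^1\Xi'\big(s\rho+(1-s)\tilde\rho\big)\,ds .$$
Here $|\Theta|\le C$ and $\int_Z|\nabla\Theta|\le C$, and $Z$ has bounded perimeter. One integration by parts bounds the right side by $C\eps$. This proves the first estimate in \eqref{transfer}.

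The second estimate follows from the same computation with $z=x$, $U=-u$, $\tilde U=-v$ and $Z=\{\tilde\ell_i>(2R+2)\eps,\ i\in I\}\cap B_M$. \qed

\section{Proof of the global second derivative estimates}\label{S4}

In this section we prove Theorem \ref{T1}. We return to the original variables and fix $x_0\in\ov P$. Let $\lambda_1\le\dots\le\lambda_n$ be the eigenvalues of $A(t)$, and let $\eps_k=\lambda_k/\lambda_{k+1}$. Since there are finitely many facets,
$$\delta_0=\min\{|\nu_i\cdot\omega_j|:\ \nu_i\cdot\omega_j\ne0\}>0 .$$

\begin{lemma}\label{gap}
Let $t$ be regular, and let $V$ be spanned by eigenvectors of $A(t)$ for $\lambda_1,\dots,\lambda_k$. If $\eps_k<c_0^2\delta_0/4$, then $V$ is $C\eps_k$-adapted.
\end{lemma}

\begin{proof}
We have
$$\nu_i\cdot\omega_j=p_ip_j^*\,\hat\nu_i\cdot\hat\omega_j,\qquad|\hat\nu_i'|\le\frac{\lambda_k}{p_i},\qquad|\hat\omega_j''|\le\frac1{\lambda_{k+1}p_j^*}.$$
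Define $I_1=\{i\in I:p_i\le2\lambda_k/c_0\}$ and $J_2=\{j\in J:p_j^*\le2/(c_0\lambda_{k+1})\}$, and let $I_2$, $J_1$ be their complements. For $i\in I_1$ and $j\in J_2$ we get $|\nu_i\cdot\omega_j|\le4\eps_k/c_0^2<\delta_0$. Hence $\nu_i\cdot\omega_j=0$.

Let $i\in I_2$, so that $|\hat\nu_i'|<c_0/2$. Take $j$ as in Lemma \ref{partner}. Then $|\hat\omega_j''|\ge c_0/2$, and so $j\in J_2$. Since $\nu_i\cdot\omega_j\ne0$, we have $p_ip_j^*\ge\delta_0$. Thus $p_i\ge c_0\delta_0\lambda_{k+1}/2$, and $|\hat\nu_i'|\le C\eps_k$.

Similarly, if $j\in J_1$, then Lemma \ref{partner} provides $i\in I_1$ with $p_ip_j^*\ge\delta_0$. Thus $p_j^*\ge c_0\delta_0/(2\lambda_k)$, and $|\hat\omega_j''|\le C\eps_k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
{\it Step 1: The differential inequalities.} For $1\le k\le n-1$ let $M_k(t)=\langle\sigma_k(H)\rangle_t$. In an orthonormal eigenbasis of $A(t)$,
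$$\sigma_k(H)=\sum_{|S|=k}\lambda_S^{-2}\det\hat H_{SS},\qquad\lambda_S=\prod_{i\in S}\lambda_i,$$
where $\hat H_{SS}$ are the principal submatrices of the rescaled Hessian. By (R3),
$$M_k\approx(\lambda_1\cdots\lambda_k)^{-2},\qquad |M_k'|\le CM_k.$$
If $S\ne\{1,\dots,k\}$, then $\lambda_S^{-2}\le\eps_k^2(\lambda_1\cdots\lambda_k)^{-2}$. By \eqref{avg} and (R3), these terms contribute at most $C\eps_k^2M_k$ to $M_k'$. At a regular time with $\eps_k$ small, the remaining term is controlled by Lemma \ref{gap} and Proposition \ref{key}. Hence, for all $t\ge0$,
$$\tfrac12(\log M_k)'\le C\eps_k+E(t),\qquad E=C\big(D+\mathbf 1_{\{t\text{ not regular}\}}\big),\qquad\int_0^\infty E\le C .$$
Define $s_k=\frac12\log M_k-\int_0^tE$ and $s_0=s_n=0$. Then $s_k=-\log(\lambda_1\cdots\lambda_k)+O(1)$. So $\eps_k\approx e^{s_{k+1}+s_{k-1}-2s_k}$, and the Lipschitz functions $s_k$ satisfy \eqref{toda} almost everywhere.

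{\it Step 2: Comparison.} Let $\bar s_k=\frac12k(n-k)\log(K(1+t))$. For large $K$ we have $s_k(0)<\bar s_k(0)$ for $1\le k\le n-1$. Suppose that $t$ is the first time at which $s_k=\bar s_k$ for some such $k$. At that time
$$Ce^{s_{k+1}+s_{k-1}-2s_k}\le Ce^{\bar s_{k+1}+\bar s_{k-1}-2\bar s_k}=\frac C{K(1+t)}<\bar s_k'(t),$$
if $K$ is large. By continuity, $s_k-\bar s_k$ is decreasing near $t$, a contradiction. Therefore
\begin{equation}\label{axes}
(\lambda_1\cdots\lambda_k)^{-2}\le C(1+t)^{k(n-k)}\qquad\text{for all }t\ge0,\ x_0\in\ov P .
\end{equation}

{\it Step 3: Conclusion.} Let $x_0\in P$. By Lemma \ref{mono}, there is $t\le C(1+|\log d(x_0)|)$ for which the section of height $2e^{-t}$ at $x_0$ is compactly contained in $P$. In the rescaling at $(x_0,t)$ this section is comparable to a ball. The right side of the rescaled equation has bounded H\"older norm there, by (R2) and the bound $\sqrt h\,|A^{\pm1}|\le C$. Caffarelli's interior estimate gives
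\begin{equation}\label{hess}
D^2u(x_0)\le CA(x_0,t)^{-2},
\end{equation}
and \eqref{main} follows from \eqref{axes}.

For \eqref{loglip}, take $x_0=\bar x=0$. We may assume that $0<\rho(x)\le1$, and we choose $h=\rho(x)$. By (R1), $|y|^2\le Ch\lambda_1^{-2}\le C|x||y|\lambda_1^{-2}$. By \eqref{strict}, $t\le C(1+|\log|x||)$. Now apply \eqref{axes} with $k=1$.
\end{proof}

\section{Characterization of $C^{1,1}$ solutions}\label{S5}

In this section we prove Theorem \ref{T3}. We call a face of dimension $n-2$ a \emph{ridge}. A point lies in the relative interior of a ridge exactly when it belongs to two facets and no more.

\subsection{Necessity}
Assume that $T$ is Lipschitz. By the equation, so is $T^{-1}$. Take $x_0\in\p P$ and normalize as in Section \ref{S2}. Along a sequence $r\to0$, the functions $r^{-2}u(rx)$ converge to a solution $u_0$ of $\det D^2u_0=1$, in $C^2$ on interior compact sets. Its gradient is a bi-Lipschitz map between the tangent cones of $P$ and $Q$. By Lemma \ref{mono}(i) and the integrability of $D$, we have $e\equiv0$ for $u_0$. So $u_0$ is homogeneous of degree $2$, and $u_0(x)=u_0^*(y)=\rho/2$.

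For vectors $\xi,\eta$, the functions $\p_\eta[(\xi\cdot x)e^{-u_0}]$ and $\p_\xi[(\eta\cdot y)e^{-u_0^*}]$ both equal $[\xi\cdot\eta-(\xi\cdot x)(\eta\cdot y)]e^{-\rho/2}$. We integrate them over the two cones, whose facets we denote by $F_i^0$ and $G_j^0$. This gives
\begin{equation}\label{balance}
\sum_i(\nu_i\cdot\eta)\int_{F_i^0}(\xi\cdot x)\,e^{-u_0}=\sum_j(\omega_j\cdot\xi)\int_{G_j^0}(\eta\cdot y)\,e^{-u_0^*}.
\end{equation}

Let $x_0$ be in the relative interior of a ridge $F_1\cap F_2$. Suppose that $T(x_0)$ lies in a single facet $G_1$. Then $\nu_2\cdot\omega_1>0$ by Lemma \ref{contact}. With $\xi=\nu_1$ and $\eta=\omega_1$, the left side of \eqref{balance} is positive and the right side is zero, which is impossible. By continuity, $T$ maps the union of the ridges of $P$ into that of $Q$, and the same holds for $T^{-1}$. The components of the rest of the boundary are the open facets, so (a) follows.

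Now $T(x_0)$ lies in $G_1$ and $G_2$ only. With the same $\xi,\eta$, \eqref{balance} states that $\nu_2\cdot\omega_1$ is a positive multiple of $\nu_1\cdot\omega_2$. This proves (b).

\subsection{Sufficiency}
Assume (a) and (b). We first show that the condition on ridges forces a splitting at every face.

\begin{lemma}\label{blocks}
Let $x_1\in\ov P$, and let $J$ index the facets that contain $x_1$. There is a partition $J=J^1\sqcup\dots\sqcup J^m$ with the following properties.

(i) $\nu_i\cdot\omega_j=0$ if $i$ and $j$ are in different blocks.

(ii) If $i\ne j$ are in the same block, there is a chain $i=i_0,\dots,i_l=j$ in it with $\nu_{i_r}\cdot\omega_{i_{r+1}}\ne0$ for all $r$.

(iii) $\R^n=E_0\oplus E_1\oplus\dots\oplus E_m$, where $E_0=\bigcap_{i\in J}\nu_i^\perp$ and $E_s=\operatorname{span}\{\omega_j:j\in J^s\}$. For $s\ge1$, no nonzero vector of $E_s$ is orthogonal to all $\nu_i$, $i\in J^s$.
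\end{lemma}

\begin{proof}
Suppose that $J=J'\sqcup J''$ and that $\nu_i\cdot\omega_j=0$ for all $i\in J'$, $j\in J''$. We claim that also $\nu_j\cdot\omega_i=0$ for these pairs.

Let $V=\operatorname{span}\{\omega_j:j\in J''\}$, and consider $z=(y',x'')$ on $\Gamma$. The functions $\ell_i$, $i\in J'$, depend only on $x''$. The functions $m_j$, $j\in J''$, depend only on $y'$. Let $Z$ be the polyhedron on which all of them are nonnegative. The map $z$ is continuous and injective on the compact set $\Gamma$. It sends the interior openly into the interior of $Z$, and by (a) it sends boundary points near $x_1$ into $\p Z$. So its image contains a neighborhood of $z(x_1)$ in $Z$.

Fix $i\in J'$ and $j\in J''$. Since $F_i$ and $G_j$ are facets, we can choose $x''$ and $y'$ separately so that $z\in Z$ is close to $z(x_1)$ and only $\ell_i$ and $m_j$ vanish at $z$. By (a), the preimage lies in $F_i$ and $F_j$ and in no other facet. Thus $F_i\cap F_j$ is a ridge, and (b) proves the claim.

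Apply the claim with $J'$ equal to the set of indices that can be reached by chains from a given index. It shows that no chain enters $J'$ from outside. So reachability is an equivalence relation, and its classes satisfy (i) and (ii).

Let $E_0^*=\bigcap_{j\in J}\omega_j^\perp$. By (a), $T$ is a homeomorphism between faces parallel to $E_0$ and $E_0^*$, so these spaces have the same dimension. By \eqref{strict}, no nonzero vector of $E_0$ is orthogonal to $E_0^*$. Hence $\R^n=E_0\oplus(E_1+\dots+E_m)$. Together with (i), this gives (iii).
\end{proof}

We now bound $A$. By \eqref{hess}, this will complete the proof of Theorem \ref{T3}. Fix $t_0$, and let
$$\N=\sup\{|A(x,t)|+|A(x,t)^{-1}|:\ x\in\ov P,\ 0\le t\le t_0\}<\infty .$$
We must bound $\N$ independently of $t_0$, so we may assume that $\N$ is large. We write $X\lesssim Y$ if $X\le C_\theta\N^\theta Y$ for every $\theta>0$. By Lemma \ref{mono}(iii), $A$ changes by a factor $\lesssim1$ on any time interval of length $C\log\N$. In particular $|A^{\pm1}|\le\N^2$ up to the time $t_0+40\log\N$.

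We use Hoffman's bound \cite{H}. For $x\in\ov P$ and any set $J$ of facets, if $\max_{i\in J}\ell_i(x)$ is small then $\bigcap_{i\in J}F_i$ is nonempty, and whenever it is nonempty its distance from $x$ is at most $C\max_{i\in J}\ell_i(x)$. The same holds in $Q$.

\smallskip
{\it Step 1: A test for regular times.} Let $t\le t_0+40\log\N$, and suppose that each $\ell_i(x)$ is either $0$ or at least $e^{-t/2}\N^{15}$. We claim that $t$ is regular at $x$, and that the active facets are the $F_i$ and $G_i$ with $\ell_i(x)=0$.

This is clear for $P$. Suppose that the hyperplane of $G_i$ is at rescaled distance less than $R$. By Hoffman's bound, $G_i$ has a point at rescaled distance at most $C\N^4$. By (R1) and (a), $F_i$ has a point at rescaled distance at most $C\N^{12}$. So $\ell_i(x)\le Ce^{-t/2}\N^{14}$. This forces $\ell_i(x)=0$, and then $T(x)\in G_i$.

\smallskip
{\it Step 2: Reduction to a face.} Fix $x_0\in\ov P$, and let $t_i=-2\log\ell_i(x_0)$, which may be infinite. Remove from $[0,t_0]$ the open intervals of radius $40\log\N$ around the $t_i$. What remains is a bounded number of intervals. Let $[t',t'']$ be one of them, and let $J=\{i:t_i>t''\}$.

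By Hoffman's bound there is $x_1\in\bigcap_{i\in J}F_i$ with $|x_1-x_0|\le Ce^{-t''/2}\N^{-20}$; if $J$ is empty we take $x_1=x_0$. For $i\notin J$ we have $\ell_i(x_1)\ge\frac12e^{-t'/2}\N^{20}$. By Step 1, every $t\in[t',t'']$ is regular at $x_1$, with active set $J$ on both sides. By (R2), $A(x_1,t)$ is comparable to $A(x_0,t)$ for these $t$. In the next two steps, $A$, $p_i$ and $p_j^*$ refer to $x_1$.

\smallskip
{\it Step 3: $A^{-1}$ is almost isotropic on each $E_s$, $s\ge1$.} Let $t\in[t',t'']$ and $i\in J$. Let $x_*$ be the barycenter of $F_i$, and put $x_2=x_1+e^{-t/2}\N^{-1}(x_*-x_1)$. By (R2), $A(x_2,t)$ is comparable to $A(x_1,t)$. By Step 1, the time $t+40\log\N$ is regular at $x_2$, and only $F_i$ and $G_i$ are active. Lemma \ref{partner} gives $p_ip_i^*\le C$ at that point and time. Therefore
$$p_ip_i^*\lesssim1\qquad\text{at }(x_1,t).$$
If $\nu_i\cdot\omega_j\ne0$, then $p_ip_j^*\ge\delta_0$, and so $p_i^*\lesssim p_j^*$. Put $b_s=\max_{j\in J^s}p_j^*$. By Lemma \ref{blocks}(ii), $p_i\lesssim1/b_s$ for all $i\in J^s$. For a unit vector $\xi\in E_s$, Lemma \ref{blocks}(iii) gives
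$$c\le\max_{i\in J^s}|\nu_i\cdot\xi|\le\max_{i\in J^s}p_i\,|A^{-1}\xi| .$$
Since $E_s$ is spanned by the $\omega_j$, $j\in J^s$, we conclude that
\begin{equation}\label{iso}
b_s\lesssim|A^{-1}\xi|\le Cb_s .
\end{equation}

\smallskip
{\it Step 4: Conclusion.} Let $E$ be one of $E_1,\dots,E_m$, or a line in $E_0$. Then $A^{-1}E$ is $0$-adapted at every $t\in[t',t'']$. Indeed, take $I_1=J_1=J^s$ if $E=E_s$, and $I_1=J_1=\emptyset$ if $E\subset E_0$. By (R3) and Proposition \ref{key}, the function $M_E(t)=\langle\det(H|_E)\rangle_t$ satisfies
$$M_E\approx\det(A^{-2}|_E),\qquad M_E'\le CD\,M_E .$$
So $M_E(t)\le CM_E(t')$. Together with \eqref{iso} and Lemma \ref{blocks}(iii), this gives $|A(t)^{-1}|\lesssim|A(t')^{-1}|$ on $[t',t'']$.

The same inequality holds at $x_0$ by Step 2, and it also holds across the removed intervals. As the number of intervals is bounded, $|A(x_0,t)^{-1}|\lesssim1$ for all $t\le t_0$. Since $|A|\le|A^{-1}|^{n-1}$, we obtain $\N\le C\N^{1/2}$. Hence $\N\le C$. \qed

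\section{Sharpness of the exponents}\label{S6}

In this section we prove Theorem \ref{T2}. We show that at the vertex of the cube the inequalities \eqref{toda} are equalities up to constants. Let $q(x)=|x|^2/2$ and $\mathcal O=(0,\infty)^n$. For $\epsilon\in[0,1)^{n-1}$ let
$$\mathcal O_\epsilon=\{y_1>0,\ y_{k+1}>\epsilon_ky_k\ \text{ for }1\le k\le n-1\},\qquad|\epsilon|=\max_k\epsilon_k .$$
We consider Brenier potentials $u$, with unit densities, between polytopes in $\mathcal O$ that coincide in $B_1$ with $\mathcal O$ and $\mathcal O_\epsilon$, respectively. We call $u$ \emph{$\eta$-flat} if $|u-q|\le\eta$ in $\mathcal O\cap B_1$, after adding a constant to $u$.

\begin{lemma}\label{flat}
There is $C_1(n)\ge1$ such that, for every small $r>0$, the following holds with $\kappa=\frac1\pi\log\frac1r$. Suppose that $u$ is $\eta$-flat, where $|\epsilon|\le\eta$ and $\eta$ is small in terms of $r$. Then there is a traceless diagonal matrix $B=\operatorname{diag}(B_1,\dots,B_n)$ such that $r^{-2}u(re^Bx)$ is $(\eta/4+C_1|\epsilon|)$-flat and
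$$|B_1+\dots+B_k-\kappa\epsilon_k|\le C_1\eta\qquad\text{for }1\le k\le n-1 .$$
\end{lemma}

\begin{proof}
Fix $r$, and consider a sequence of solutions with $\eta\to0$ and $\epsilon/\eta\to\bar\epsilon$. It suffices to prove the conclusion for large indices along a subsequence.

{\it Step 1: Compactness.} Let $w=(u-q)/\eta$ and $w^*=(u^*-q)/\eta$. Flatness and convexity, together with $T\in\ov{\mathcal O}$, give $|T(x)-x|\le C\sqrt\eta$ in $\mathcal O\cap B_{9/10}$. For $y\in\mathcal O\cap B_{9/10}$, the supremum that defines $u^*(y)$ is attained within distance $2\sqrt\eta$ of $y$. Thus $|w|,|w^*|\le1$ in this set, and $w+w^*\ge0$ by Young's inequality.

The functions $u$ and $u^*$ are nondecreasing in each variable, so their even extensions across the coordinate hyperplanes are convex. The equation implies $\Delta u\ge n$ in $\mathcal O\cap B_1$ and $\Delta u^*\ge n$ in $\mathcal O_\epsilon\cap B_1$. Therefore the even extension of $w$ is subharmonic. So is that of $w^*+\sum_i\varphi_\eta(y_i)$, where $\varphi_\eta(0)=\varphi_\eta'(0)=0$ and $\varphi_\eta''=\frac n\eta\mathbf 1_{[-\eta,\eta]}$. Note that $\varphi_\eta$ is $n$-Lipschitz and converges uniformly to $n|s|$.

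By Caccioppoli's inequality, $w$ and $w^*$ are bounded in $H^1(B_{4/5})$. Along a subsequence they converge in $L^2$ to functions $\phi$ and $\phi^*$. Also $\int_{\mathcal O\cap B_{4/5}}|T-x|^2\le C\eta^2$. The identity
$$w^*(T(x))=-w(x)-\frac{|T(x)-x|^2}{2\eta},$$
together with the fact that $T$ preserves measure, shows that $\phi^*=-\phi$.

{\it Step 2: The limit problem.} For $\zeta\in C_c^\infty(B_{3/4})$ we have $\int\zeta(T(x))\,dx=\int_{\mathcal O_\epsilon}\zeta\,dy$. We expand this identity, as in \cite{GO}, and pass to the limit:
$$\int_{\mathcal O}\nabla\zeta\cdot\nabla\phi=-\sum_k\bar\epsilon_k\int_{\p\mathcal O\cap\{x_{k+1}=0\}}x_k\,\zeta .$$
So $\phi$ is harmonic, with $\p_1\phi=0$ on $\{x_1=0\}$ and $\p_{k+1}\phi=\bar\epsilon_kx_k$ on $\{x_{k+1}=0\}$. In the quadrant, the harmonic function
$$\Psi(s_1,s_2)=\frac1\pi\operatorname{Re}\Big[(s_1+is_2)^2\log\frac{s_1+is_2}i\Big]$$
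satisfies $\p_2\Psi(s_1,0)=s_1$ and $\p_1\Psi(0,s_2)=0$. Hence $\phi-\sum_k\bar\epsilon_k\Psi(x_k,x_{k+1})$ extends to a bounded harmonic function in $B_{3/4}$ that is even in each variable.

In particular $\phi$ is continuous. The sub-mean value inequality then gives $w\le\phi+o(1)$ and $w^*\le-\phi+o(1)$, uniformly in $B_{1/2}$. Since $w\ge-w^*$, the convergence $w\to\phi$ is uniform there.

{\it Step 3: Rescaling.} We have $\Psi(rs)=r^2\Psi(s)-\kappa r^2(s_1^2-s_2^2)$. So in $\mathcal O\cap B_{2r}$,
$$\phi=\phi(0)+\sum_id_ix_i^2-\kappa\sum_k\bar\epsilon_k(x_k^2-x_{k+1}^2)+O(|\bar\epsilon|r^2+r^4).$$
Here $\sum d_i=0$, and the $d_i$ and the implied constant are bounded in terms of $n$. Define $B$ so that the quadratic part of $\eta\phi$ in this expansion is $-\sum B_ix_i^2$. Then $B$ satisfies the required estimate, and $(1-2B_i)e^{2B_i}=1+O(\kappa^2\eta^2)$. Therefore $r^{-2}u(re^Bx)$ is $(Cr^2\eta+C|\epsilon|+o(\eta))$-flat, and the lemma follows for small $r$.
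\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
We first fix $r$ small, so that $\kappa$ is large, and then take $\eps$ small. By the stability of Brenier potentials, $u$ is $\eta_*$-flat with $\eta_*\to0$ as $\eps\to0$. We apply Lemma \ref{flat} repeatedly to
$$u_j(x)=r^{-2j}u(r^jA_jx),\qquad A_0=I,\qquad A_{j+1}=A_je^{B}.$$
Write $A_j=\operatorname{diag}(\lambda_1,\dots,\lambda_n)$, where the entries are no longer listed in increasing order. Put
$$\delta_j=\frac\eps{1+2\kappa\eps j},\qquad\xi_k=\log(\lambda_1\cdots\lambda_k)-\frac{k(n-k)}2\log(1+2\kappa\eps j),\qquad\xi_0=\xi_n=0 .$$
In $B_1$, the target of $u_j$ is $\mathcal O_\epsilon$ with
$$\epsilon_k=\eps k(n-k)\frac{\lambda_{k+1}}{\lambda_k}=k(n-k)\,\delta_j\,e^{\xi_{k+1}+\xi_{k-1}-2\xi_k}.$$

We show by induction that $|\xi_k|\le\frac12k(n-k)$ for all $k$, and that $u_j$ is $\eta_j$-flat with $\eta_j=2^{-j}\eta_*+C_2\delta_j$. Here $C_2$ is a large dimensional constant. While the bound on the $\xi_k$ holds, we have $|\epsilon|\le C\delta_j$. So Lemma \ref{flat} applies, and it propagates the flatness because $\delta_{j+1}\ge\delta_j/2$. It also shows that the increment of $\xi_k$ from step $j$ to step $j+1$ is
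$$\kappa\,k(n-k)\,\delta_j\big(e^{\xi_{k+1}+\xi_{k-1}-2\xi_k}-1\big)+O(\delta_j)+O(2^{-j}\eta_*),$$
with dimensional constants, provided that $\kappa^2\eps\le1$.

For small $\eps$, each increment is less than $1/8$ in absolute value, and the last error terms add up to less than $1/8$ over all $j$. If $\xi_k\ge\frac12k(n-k)-\frac14$, then $\xi_{k+1}+\xi_{k-1}-2\xi_k\le-\frac12$. Since $\kappa$ is large, the first two terms of the increment then have a negative sum. In the same way their sum is positive if $\xi_k\le-\frac12k(n-k)+\frac14$. So $|\xi_k|$ never exceeds $\frac12k(n-k)$, and the induction is complete.

It follows that $\lambda_k\approx j^{(n+1-2k)/2}$ for $j\ge1$, with constants that depend on $\eps$. Let $\bar x=\frac1{2n}(1,\dots,1)$ and $x^j=r^jA_j\bar x$. By flatness and Pogorelov's estimate, $D^2u_j(\bar x)\approx I$. Therefore
$$\sigma_k(D^2u(x^j))\approx\sigma_k(A_j^{-2})\approx j^{k(n-k)},\qquad|\log d(x^j)|\approx j .$$
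Flatness also gives $\p_nu_j(e_n/2)-\p_nu_j(0)\ge1/4$. With $r_j=r^j\lambda_n/2$, this becomes
$$|T(r_je_n)-T(0)|\ge\tfrac12r_j\lambda_n^{-2}\ge c\,r_j|\log r_j|^{n-1}.\qedhere$$
\end{proof}

\end{document}
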